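\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,bm,stmaryrd,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\bm{X}}
\newcommand{\Y}{\bm{Y}}
\newcommand{\Z}{\bm{Z}}
\newcommand{\W}{\bm{W}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bw}{\bm{w}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bz}{\bm{z}}
\newcommand{\be}{\bm{e}}
\newcommand{\bn}{\bm{n}}
\newcommand{\bff}{\bm{f}}
\newcommand{\bph}{\bm{\varphi}}
\newcommand{\bps}{\bm{\psi}}
\newcommand{\bxi}{\bm{\xi}}
\newcommand{\bnu}{\bm{\nu}}
\newcommand{\p}{\partial}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jump}[1]{\llbracket #1\rrbracket}
\newcommand{\mc}[1]{\mathcal{#1}}

\numberwithin{equation}{section}
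\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\allowdisplaybreaks

\begin{document}
\title{The slender body free boundary problem with contact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed, inextensible elastic filaments of radius $\epsilon$ coupled to a 3D Stokes fluid by the slender body Neumann-to-Dirichlet map. The filaments may be knotted and linked, and they interact by frictionless contact when their surfaces come within a prescribed fraction of a radius. For one thin filament, or for several with rationally independent lengths, we prove global existence and uniqueness for data of any bending energy and any topology, and subconvergence to equilibrium. We then derive resistive force theory from the 3D problem as $\epsilon\to0$, with a rate and past the first collision. At fixed contact distance the limit holds for all time. When the contact distance also vanishes, the limit is resistive force theory with a non-crossing constraint, and it holds as long as the contacts are transverse. For Borromean rings this is for all time, and the limit differs from the classical theory.
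\end{abstract}

\maketitle
\tableofcontents
\setlength{\parskip}{5pt}

\section{Introduction}
We study the relaxation of finitely many closed elastic filaments of radius $0<\epsilon\ll1$ in three-dimensional Stokes flow. The filaments are inextensible, may be knotted and linked in any way, and may collide.

Fix lengths $l_1,\dots,l_m$ and let $\T$ be the disjoint union of the circles $\T_i=\R/l_i\mathbb Z$. We write $\abs{s-s'}$ for the distance along $\T$, which is infinite between different circles. The centerlines are described by one arclength-parameterized map $\X(\cdot,t):\T\to\R^3$, which we call a curve. The filaments occupy the set $\Sigma_\epsilon$ of points at distance less than $\epsilon$ from it. The slender body free boundary problem of Ohm \cite{ohm} is
\begin{equation}\label{eq:free}
\X_t=\frac{4\pi}{\abs{\log\epsilon}}\,\mc L_\epsilon(\X)\big[-\X_{ssss}+(\tau\X_s)_s\big]\,,\qquad \abs{\X_s}=1\,.
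\end{equation}
Here $\tau$ is the tension, and $\mc L_\epsilon$ is the slender body Neumann-to-Dirichlet (NtD) map, obtained by solving the Stokes equations outside $\Sigma_\epsilon$ (section \ref{subsec:NtD}). The prefactor fixes the unit of time.

For one well-separated filament, \eqref{eq:free} is locally well-posed on a time interval depending on $\epsilon$ \cite{ohm}. Two basic questions remain. The first is the behavior for large times, which is raised in \cite{ohm} and described as open in \cite{ohm26}. The second is whether \eqref{eq:free} justifies resistive force theory (RFT), in which $4\pi\abs{\log\epsilon}^{-1}\mc L_\epsilon$ is replaced by ${\bf I}+\X_s\otimes\X_s$. For general data both questions lead to collisions. An embedded closed elastica is a circle or a torus knot \cite{LS}, so most knots have no equilibrium free of contact. RFT, on the other hand, lets strands pass through one another.

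We therefore complete \eqref{eq:free} by the usual law of frictionless contact between rods. Fix any $\eta>0$ and a contact distance $\rho\ge(2+\eta)\epsilon$. Writing $\jump{\bph}(s,s')=\bph(s)-\bph(s')$, we require the curve to lie in
\[
\mc K_\rho=\big\{\X\in H^2(\T):\ \abs{\X_s}=1,\ \ \abs{\jump\X(s,s')}\ge\rho\ \text{ whenever }\abs{s-s'}\ge2\rho\big\}\,.
\]
The contact set $\mc C(\X)$ consists of the pairs with $\abs{s-s'}\ge2\rho$ and $\abs{\jump\X}=\rho$. On it we set $\bn=\jump\X/\rho$. The \emph{slender body free boundary problem with contact} is
\begin{equation}\label{eq:contact}
\begin{gathered}
\X_t=\frac{4\pi}{\abs{\log\epsilon}}\,\mc L_\epsilon(\X)\big[-\X_{ssss}+(\tau\X_s)_s+\bff_{\rm c}\big]\,,\qquad \X(\cdot,t)\in\mc K_\rho\,,\\
\langle\bff_{\rm c},\bph\rangle=\int_{\mc C(\X)}\bn\cdot\jump\bph\,d\mu\,,
\end{gathered}
\end{equation}
where the contact pressure $\mu$ is an unknown nonnegative measure. While $\mc C(\X)$ is empty, this is \eqref{eq:free}. Our first result assumes nothing about the size of the energy, the topology, or the structure of the contact set. Solutions are defined in section \ref{subsec:NtD}.

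\begin{theorem}[Global well-posedness]\label{thm:global}
Let $M,\eta>0$, and let $l_1,\dots,l_m$ be linearly independent over $\mathbb Q$ (no condition if $m=1$). There is $\rho_0>0$ such that if $(2+\eta)\epsilon\le\rho\le\rho_0$ and $\X^{\rm in}\in\mc K_\rho$ satisfies
\[
\norm{\X^{\rm in}_{ss}}_{L^2}\le M\,,\qquad\norm{\X^{\rm in}_{ssss}}_{L^2}\le\epsilon^{-2}\,,
\]
then \eqref{eq:contact} has a unique solution $\X=\X^{\epsilon,\rho}$ on $[0,\infty)$ with initial value $\X^{\rm in}$. It preserves the link type, satisfies the energy identity \eqref{eq:energy}, and obeys
\begin{equation}\label{eq:nokink}
\norm{\X_{sss}(t)}_{L^2}\le\epsilon^{-7/4}\,,\qquad\epsilon\norm{\X_{ss}(t)}_{L^\infty}\le\epsilon^{1/8}\qquad\text{for all }t\ge0\,.
\end{equation}
Every sequence $t_j\to\infty$ has a subsequence along which $\X(t_j)$, after a translation of each filament, converges in $C^2$ to a steady state of \eqref{eq:contact} with the same link type.
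\end{theorem}

The limit problem is \emph{RFT with contact},
\begin{equation}\label{eq:RFT}
\Y_t=({\bf I}+\Y_s\otimes\Y_s)\big[-\Y_{ssss}+(\tau\Y_s)_s+\bff_{\rm c}\big]\,,\qquad\abs{\Y_s}=1\,.
\end{equation}
For thickness $\rho>0$ the contact law is the one above. For thickness zero, strands may touch but not cross, and they push on each other along their common normal (section \ref{subsec:RFT}). We call a curve \emph{transverse} if it has no triple point and the two tangents at each double point are not parallel.

\begin{theorem}[Convergence to RFT through collisions]\label{thm:limit}
Let $M$, $\eta$, $l_i$, $\rho_0$ be as in Theorem \ref{thm:global}. Fix an embedded curve $\X^{\rm in}\in H^4(\T)$ with $\norm{\X^{\rm in}_{ss}}_{L^2}\le M$.

{\rm(a)} Fix $\rho\le\rho_0$ with $\X^{\rm in}\in\mc K_\rho$. Then \eqref{eq:RFT} has a unique global solution $\Y$ of thickness $\rho$ starting from $\X^{\rm in}$. For each $T<\infty$ there is $C$ such that, for all small $\epsilon$,
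\[
\norm{\X^{\epsilon,\rho}-\Y}_{L^\infty(0,T;L^2)\cap L^2(0,T;H^2)}\le C\abs{\log\epsilon}^{-1/2}\,.
\]

{\rm(b)} Equation \eqref{eq:RFT} has a unique maximal solution $\Y$ of thickness zero starting from $\X^{\rm in}$, defined on $[0,T_*)$. If $T_*<\infty$, then $\Y(t)$ converges in $C^1$ as $t\uparrow T_*$ to a curve which is not transverse. For each $T<T_*$ there is $C$ such that, for all small $\rho$ and all $\epsilon\le\rho/(2+\eta)$,
\[
\norm{\X^{\epsilon,\rho}-\Y}_{L^\infty(0,T;L^2)\cap L^2(0,T;H^2)}\le C\big(\abs{\log\epsilon}^{-1/2}+\rho^{1/2}\big)\,.
\]
\end{theorem}

Part (b) includes the case $\rho=(2+\eta)\epsilon$. Contacts may form, slide and open any number of times before $T_*$. The next example shows that the contact force really survives in the limit.

\begin{corollary}[Borromean rings]\label{cor:rings}
Let $\X^{\rm in}$ consist of three ellipses centered at the origin, the $i$th with semiaxes $r_i^-\be_i$ and $r_i^+\be_{i+1}$, where $r_i^+>r_{i+1}^-$ (indices modulo $3$). Suppose that their eccentricities are small and that their lengths are close to $1$ and rationally independent. Then $T_*=\infty$ in Theorem \ref{thm:limit}(b), and there is no time after which $\Y$ solves classical RFT, that is, \eqref{eq:RFT} with $\bff_{\rm c}=0$.
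\end{corollary}

There are two main difficulties. The first is that the contact pressure and the tension can balance each other, as in a knot pulled tight, and then neither is bounded by the other forces. We exclude this by constructing a deformation which opens all contacts at once without stretching the curve. The second is that $\mc L_\epsilon$ loses its meaning when the curvature reaches $1/\epsilon$, which neither the energy nor the constraint prevents. We show that the dissipation rate cannot rise through the level $\epsilon^{-5}$. At that level the velocity must oscillate on scales below $\epsilon$, where third-order smoothing dominates all other terms. Below that level, the force balance gives \eqref{eq:nokink}.

The contact law is a modeling hypothesis added to \eqref{eq:free}, representing surface roughness or a steric layer of width at least $\eta\epsilon$. We make no claim about ideally smooth filaments at gaps $o(\epsilon)$, where lubrication matters (compare \cite{HT}). We also do not identify the zero-thickness limit after $T_*$, or prove that the steady state in Theorem \ref{thm:global} is independent of the subsequence.

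Section \ref{sec:NtD} contains estimates for the NtD map which are uniform up to contact. Section \ref{sec:TDP} bounds the tension and the contact pressure. Theorem \ref{thm:global} is proved in section \ref{sec:evolution}, and Theorem \ref{thm:limit} and Corollary \ref{cor:rings} in section \ref{sec:limit}.

\subsection{Related models and results}
The map $\mc L_\epsilon$ was introduced by Mori, Ohm and Spirn \cite{MOS}, and the local theory in \cite{ohm} rests on the decomposition of $\mc L_\epsilon$ in \cite{ohm24}. That decomposition requires $\epsilon$ to be small relative to the separation of the strands, so we do not use it. From \cite{MOS} we take the variational formulation and the idea of proving a uniform Korn inequality by extension into the filament.

The closest global result is due to Ohm \cite{ohm26}. There $\mc L_\epsilon$ is replaced by the Fourier multipliers of a straight cylinder, and the resulting model is shown to be globally well-posed and to converge to RFT at the rate $\abs{\log\epsilon}^{-1/2}$. Albritton and Ohm \cite{AO} prove global well-posedness and convergence to elasticae for RFT itself. Both models allow the curve to cross itself. For rigid filaments in a 3D Stokes fluid, H\"ofer, Prange and Sueur \cite{HPS} obtain the limit dynamics at the same rate, up to the first collision. Our Proposition \ref{prop:RFT} follows their comparison with a line of Stokeslets.

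The statics of rods with self-contact is well developed. Minimizers under a thickness constraint were constructed in \cite{GMSM}. Contact forces were obtained as measures by Schuricht and von der Mosel \cite{SM}, under a transversality hypothesis, and for tight knots in \cite{CFKS}. The separation argument in Proposition \ref{prop:mult} is the standard one behind such results; the new point is a quantitative bound valid for every thin curve of bounded energy. For zero-thickness limits of minimizers, known as elastic knots, see \cite{GRM,Miura,RM}.

In dynamics, self-avoidance is often enforced by a repulsive potential, both in geometric flows \cite{LinS} and in fiber simulations \cite{MD}. For viscoelastic solids with hard self-contact, weak solutions are constructed in \cite{KR,CGK}. Like these works we use minimizing movements \cite{AGS}. We know of no earlier existence and uniqueness theorem for the bending flow of space curves with hard self-contact, even with local drag.

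\subsection{The slender body NtD map}\label{subsec:NtD}
Throughout, $L=\abs{\log\epsilon}$, and $\norm\cdot$ and $\norm\cdot_\infty$ are the norms of $L^2(\T)$ and $L^\infty(\T)$. Constants denoted by $c$ or implied by $\lesssim$ depend only on $M$, $\eta$ and the lengths, as does the smallness of $\rho_0$. We may assume $\eta\le1$. Let
\[
\mc A_M=\{\X\in H^2(\T):\abs{\X_s}=1,\ \norm{\X_{ss}}\le M\}\,.
\]
We call $\X$ \emph{admissible} if $\X\in\mc A_M\cap\mc K_\rho\cap H^3$ and $\epsilon\norm{\X_{ss}}_\infty\le1/8$. Then $\Sigma_\epsilon$ is an embedded tube (section \ref{subsec:geom}). Let $\Omega=\R^3\setminus\overline{\Sigma_\epsilon}$, let $\dot H^1(\Omega)=\{\bu\in L^6:\nabla\bu\in L^2\}$, and let $\E(\bu)$ be the symmetric gradient.

For $\bv\in H^{1/2}(\T)$ there is a unique solution $(\bu_{\bv},p)\in\dot H^1(\Omega)\times L^2(\Omega)$ of
\[
-\Delta\bu+\nabla p=0\,,\quad\div\bu=0\quad\text{in }\Omega\,,\qquad\bu=\bv(s)\quad\text{on the boundary of cross section }s\,;
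\]
see \cite[Chapter V]{Galdi}. By definition, $\mc L_\epsilon[\bff]=\bv$ means that $\bff(s)$ is the force per unit length exerted on this flow by cross section $s$. By Green's formula, this says that $\frac L{4\pi}\langle\bff,\bph\rangle=a_{\X}(\bv,\bph)$ for all $\bph$, where
\[
a_{\X}(\bv,\bph)=\frac L{4\pi}\int_\Omega2\,\E(\bu_{\bv}):\E(\bu_{\bph})\,d\bx\,.
\]

\begin{definition}
A solution of \eqref{eq:contact} is a path of admissible curves $\X\in H^1(0,T;H^2)\cap L^\infty(0,T;H^3)$ with $\X_t\in L^\infty(0,T;H^{1/2})$, for every finite $T$, with the following property. For a.e.\ $t$ there are $\tau\in L^2(\T)$ and a finite measure $\mu\ge0$ on $\mc C(\X(t))$ such that $F=a_{\X}(\X_t,\cdot)$ satisfies
\begin{equation}\label{eq:FB}
F(\bph)+\int_\T\big(\X_{ss}\cdot\bph_{ss}+\tau\X_s\cdot\bph_s\big)\,ds=\int\bn\cdot\jump\bph\,d\mu\qquad\text{for all }\bph\in H^2(\T)\,.
\end{equation}
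\end{definition}

At a.e.\ $t>0$ we have $\X_s\cdot\X_{ts}=0$. We also have $\bn\cdot\jump{\X_t}=0$ on the contact set, since $\abs{\jump\X}$ has a minimum in time there. Taking $\bph=\X_t$ gives
\begin{equation}\label{eq:energy}
\frac12\norm{\X_{ss}(t)}^2+\int_0^ta_{\X}(\X_t,\X_t)\,dt'=\frac12\norm{\X^{\rm in}_{ss}}^2\,.
\end{equation}

\subsection{Resistive force theory with contact}\label{subsec:RFT}
The RFT counterpart of $a_{\X}$ is
\[
a^0_{\Y}(\bv,\bph)=\int_\T\bv\cdot\big({\bf I}-\tfrac12\Y_s\otimes\Y_s\big)\bph\,ds\,.
\]
A solution of \eqref{eq:RFT} on $[0,T)$ is a path $\Y\in H^1_{\rm loc}([0,T);L^2)$ in $\mc A_M$ which satisfies \eqref{eq:FB} for a.e.\ $t$, with $\Y$ in place of $\X$ and $F=a^0_{\Y}(\Y_t,\cdot)$. By interpolation, such a path is continuous in $C^1(\T)$. For thickness $\rho>0$ we require $\Y(t)\in\mc K_\rho$ and define $\mc C$ and $\bn$ as before.

For thickness zero we require $\Y(t)$ to be transverse, and $\mc C(\Y)$ is the finite set of pairs $q=(s,s')$ with $s\ne s'$ and $\jump\Y(q)=0$. The normal $\bn$ is now part of the solution, and records on which side of one strand the other lies. It is a continuous unit vector field on $\{(q,t):q\in\mc C(\Y(t))\}$, orthogonal to both tangents and odd under exchange of $s$ and $s'$. The non-crossing condition is that, for every contact point $(q_0,t_0)$,
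\begin{equation}\label{eq:noncross}
\jump\Y(q,t)\ \text{ is not a negative multiple of }\ \bn(q_0,t_0)\quad\text{for $(q,t)$ near $(q_0,t_0)$}\,.
\end{equation}

\section{SB NtD map up to contact}\label{sec:NtD}

\subsection{Geometry}\label{subsec:geom}
Let $\ell=\min\{(4M)^{-2},1/4\}$. If $\X\in\mc A_M$, then $l_i\ge4\pi^2/M^2>4\ell$ by Fenchel's theorem, and
\begin{equation}\label{eq:local}
\abs{\jump{\X_s}}\le M\abs{s-s'}^{1/2}\le\tfrac14\,,\qquad\abs{\jump\X}\ge\tfrac34\abs{s-s'}\qquad\text{for }\abs{s-s'}\le\ell\,.
\end{equation}
Covering $\T$ by arcs of length $\ell$, we obtain
\begin{equation}\label{eq:ahlfors}
\big|\{s:\abs{\X(s)-\bx}\le r\}\big|\lesssim r\qquad\text{for all }\bx\in\R^3,\ r>0\,.
\end{equation}
We take $\rho_0\le\ell/4$. By \eqref{eq:local}, a curve in $\mc A_M\cap\mc K_\rho$ is embedded and its contact pairs satisfy $\abs{s-s'}>\ell$. These pairs are thus local minima of $\abs{\jump\X}$, so $\bn$ is orthogonal to both tangents.

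Let $\X$ be admissible and $b=1+\eta/2$. Suppose that $\bx$ is at distance less than $b\epsilon$ from both $\X(s)$ and $\X(\sigma)$. Then $\abs{\X(s)-\X(\sigma)}<\rho$, so $\abs{s-\sigma}<2\rho$, and \eqref{eq:local} gives $\abs{s-\sigma}\le4\epsilon$. Hence
\begin{equation}\label{eq:convex}
\big((\X-\bx)\cdot\X_s\big)_s=1+(\X-\bx)\cdot\X_{ss}\ge\tfrac14\qquad\text{between $s$ and $\sigma$}\,.
\end{equation}
Let $r_{\X}$ be the distance to the curve. By \eqref{eq:convex}, each point of $U=\{r_{\X}<b\epsilon\}$ has a unique representation $\bx=\X(s)+\by$ with $\by\perp\X_s(s)$ and $\abs\by<b\epsilon$. Writing $s=s_{\X}(\bx)$, we have
\begin{equation}\label{eq:grads}
\nabla r_{\X}=\frac{\by}{\abs\by}\,,\qquad\nabla s_{\X}=\frac{\X_s}{1-\by\cdot\X_{ss}}\,.
\end{equation}
Expressing $\by$ in a periodic normal frame of bounded twist gives coordinates $(s,r,\theta)$ on $U$. Over any arc of length at most $2\epsilon$, they identify $U$ with a straight cylinder by a uniformly bi-Lipschitz map. We write $S=U\cap\Omega$ for the fluid shell.

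\subsection{Uniform bounds}
\begin{lemma}\label{lem:korn}
Let $\X$ be admissible and $\bu\in\dot H^1(\Omega)$.

{\rm(a)} There is an extension $\bar\bu$ of $\bu$ with $\norm{\nabla\bar\bu}_{L^2(\R^3)}\lesssim\norm{\E(\bu)}_{L^2(\Omega)}$.

{\rm(b)} Suppose that $\bu$ solves the Stokes equations with pressure $p\in L^2(\Omega)$. If $\bw\in\dot H^1(\Omega)$ has the same trace as $\bu$, and $\div\bw=0$ outside $S$, then
\[
\norm{\E(\bu)}_{L^2(\Omega)}\le\norm{\E(\bw)}_{L^2(\Omega)}+c\norm{\div\bw}_{L^2(S)}\,.
\]
\end{lemma}

\begin{proof}
Cover each circle by arcs of a common length in $[\epsilon,2\epsilon]$, with consecutive arcs overlapping by half. Let $\chi_j(s)$ be a subordinate partition of unity with $\abs{\chi_j'}\lesssim1/\epsilon$, and let $S_j$ be the part of $S$ over the $j$th arc. The inequalities of Korn, Poincar\'e and Ne\v cas hold on a John domain of unit diameter, with constants depending only on the John constant \cite{ADM,DRS}. After scaling they therefore hold uniformly on the $S_j$. This gives rigid motions $\bm R_j$ and, in case (b), constants $p_j$ such that
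\[
\norm{\nabla(\bu-\bm R_j)}_{L^2(S_j)}+\epsilon^{-1}\norm{\bu-\bm R_j}_{L^2(S_j)}+\norm{p-p_j}_{L^2(S_j)}\lesssim\norm{\E(\bu)}_{L^2(S_j)}\,.
\]
Define $\bm R=\sum\chi_j\bm R_j$ and $\bar p=\sum\chi_jp_j$ on all of $U$. The affine functions $\bm R_j-\bm R_{j+1}$ and $p_j-p_{j+1}$ are controlled by their norms on $S_j\cap S_{j+1}$. Hence each of
\[
\norm{\E(\bm R)}_{L^2(U)},\quad\norm{\nabla(\bu-\bm R)}_{L^2(S)},\quad\epsilon^{-1}\norm{\bu-\bm R}_{L^2(S)},\quad\norm{p-\bar p}_{L^2(S)},\quad\epsilon\norm{\nabla\bar p}_{L^2(U)}
\]
is at most $c\norm{\E(\bu)}_{L^2(S)}$. To extend $\bu$, reflect $\bu-\bm R$ across $r=\epsilon$, cut it off within distance $\eta\epsilon/2$, and add $\bm R$. Then $\norm{\E(\bar\bu)}_{L^2(\R^3)}\lesssim\norm{\E(\bu)}_{L^2(\Omega)}$, and Korn's inequality on $\R^3$ gives (a).

For (b) we first bound $p$ on $S$. Let $\bz=\nabla\Delta^{-1}(p\,1_S)$ on $\R^3$, so that $\norm{\nabla\bz}_{L^2}=\norm p_{L^2(S)}$. By \eqref{eq:ahlfors}, a ball of radius $r$ meets $U$ in volume $\lesssim\min(r^3,\epsilon^2r)$. Thus $\sup_{\bx}\int_U\abs{\bx-\bx'}^{-2}d\bx'\lesssim\epsilon$, and Schur's test gives $\norm\bz_{L^2(U)}\lesssim\epsilon\norm p_{L^2(S)}$. Let $\chi$ be a cutoff supported in $U$ and equal to $1$ near $\overline{\Sigma_\epsilon}$, with $\abs{\nabla\chi}\lesssim1/\epsilon$. Test the Stokes equations with $(1-\chi)\bz$. Since $\div(\chi\bz)=0$ in $\Sigma_\epsilon$, we get
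\[
\norm p^2_{L^2(S)}=\int_\Omega p\div\bz=\int_\Omega2\E(\bu):\E((1-\chi)\bz)+\int_S(p-\bar p)\div(\chi\bz)-\int_U\chi\bz\cdot\nabla\bar p\,.
\]
Therefore $\norm p_{L^2(S)}\lesssim\norm{\E(\bu)}_{L^2(\Omega)}$. Now (b) follows from $\int_\Omega2\E(\bu):\E(\bu-\bw)=-\int_Sp\div\bw$.
\end{proof}

\begin{proposition}\label{prop:coercive}
For admissible $\X$ and $\bv\in H^{1/2}(\T)$,
\begin{equation}\label{eq:coercive}
\norm\bv^2+\epsilon\norm\bv^2_{H^{1/2}}\lesssim a_{\X}(\bv,\bv)\lesssim L\big(\norm\bv^2+\epsilon\norm\bv_{H^{1/2}}^2\big)\,.
\end{equation}
\end{proposition}

\begin{proof}
The upper bound follows from Lemma \ref{lem:korn}(b) with $\bw=\chi\,e^{-(r-\epsilon)\abs{\p_s}}\bv$, where $\chi$ is the cutoff above.

For the lower bound let $\bu=\bu_{\bv}$, and let $\lambda$ be the measure $ds\,d\theta/2\pi$ on $\p\Sigma_\epsilon$. By \eqref{eq:ahlfors}, it gives mass $\lesssim\min(r^2/\epsilon,r)$ to balls of radius $r$. Hence $\sup_{\bx}\int\abs{\bx-\bx'}^{-1}d\lambda(\bx')\lesssim L$, and Schur's test gives $\norm{\bv\lambda}^2_{\dot H^{-1}(\R^3)}\lesssim L\norm\bv^2$. By Lemma \ref{lem:korn}(a),
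\[
\norm\bv^2=\int\bar\bu\cdot\bv\,d\lambda\lesssim L^{1/2}\norm\bv\,\norm{\nabla\bar\bu}_{L^2}\lesssim\norm\bv\,a_{\X}(\bv,\bv)^{1/2}\,.
\]
Finally, for fixed $\theta$ and wavenumbers $\abs k\ge1/\epsilon$, the Fourier coefficients in $s$ satisfy
$\abs k\abs{\hat\bv_k}^2\lesssim\int_\epsilon^{b\epsilon}(k^2\abs{\hat\bu_k}^2+\abs{\p_r\hat\bu_k}^2)\,dr$.
Summing in $k$ and integrating against $\epsilon\,d\theta$ gives $\epsilon\norm\bv_{H^{1/2}}^2\lesssim\norm\bv^2+\norm{\nabla\bu}^2_{L^2(S)}$.
\end{proof}

\subsection{Dependence on the curve}
The obvious map between two tubes, which matches their cross sections, costs the $C^2$ distance between the curves. We do not control this distance, so we move points along normal rays instead and then correct the boundary values.

\begin{proposition}\label{prop:shape}
There is $\omega_0>0$ with the following property. Let $\X,\Y$ be admissible, $\Z=\X-\Y$, and $\omega=\epsilon^{-1}\norm\Z_\infty+\norm{\Z_s}_\infty\le\omega_0$. Then for $\bv\in H^2(\T)$,
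\begin{equation}\label{eq:shape}
\begin{gathered}
a_{\Y}(\bv,\bv)^{1/2}\le(1+c\omega)\,a_{\X}(\bv,\bv)^{1/2}+cL^{1/2}\mc R\,,\\
\mc R=\epsilon\omega\norm{\bv_s}+\epsilon^2\omega\norm{\bv_{ss}}+\epsilon^2\big(\norm{\Z_{ss}}+\epsilon\omega\norm{\X_{sss}}\big)\norm{\bv_s}_\infty\,.
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
Let $V=\{\abs{r_{\X}-\epsilon}<\eta\epsilon/4\}$. Since $\abs{r_{\X}-r_{\Y}}\le\epsilon\omega$, both $s=s_{\X}(\bx)$ and $\sigma=s_{\Y}(\bx)$ are defined for $\bx\in V$, and $\abs{\bx-\X(\sigma)}<b\epsilon$. The function $(\X-\bx)\cdot\X_s$ vanishes at $s$. It is $O(\epsilon\omega)$ at $\sigma$, where $(\Y-\bx)\cdot\Y_s$ vanishes. By \eqref{eq:convex} and then \eqref{eq:grads},
\begin{equation}\label{eq:feet}
\begin{gathered}
\abs{s-\sigma}\lesssim\epsilon\omega\,,\qquad\abs{\nabla r_{\X}-\nabla r_{\Y}}\lesssim\omega\,,\\
\abs{\nabla s_{\X}-\nabla s_{\Y}}\lesssim\omega+\epsilon\abs{\Z_{ss}(\sigma)}+\epsilon\abs{\X_{ss}(\sigma)-\X_{ss}(s)}\,.
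\end{gathered}
\end{equation}
Let $\zeta$ be a cutoff supported in $V$ and equal to $1$ where $\abs{r_{\X}-\epsilon}\le\eta\epsilon/8$, with $\abs{\nabla\zeta}\lesssim1/\epsilon$. Define
\[
\Theta(\bx)=\bx+\zeta\,(r_{\Y}-r_{\X})\nabla r_{\X}\,.
\]
Then $\abs{\nabla\Theta-{\bf I}}\lesssim\omega$, so $\Theta$ is a bi-Lipschitz map of $\R^3$ onto itself. On $V$ we have $s_{\X}\circ\Theta=s_{\X}$ and $r_{\X}\circ\Theta=r_{\X}+\zeta(r_{\Y}-r_{\X})$. Hence $\Theta$ maps the fluid domain of $\Y$ onto that of $\X$. If $\bu$ is the Stokes flow about $\X$ with boundary value $\bv$, then
\[
\bw=\bu\circ\Theta+\zeta\,(\bv\circ s_{\Y}-\bv\circ s_{\X})
\]
has boundary value $\bv$ on the tube about $\Y$, and it is divergence free outside $V$.

By Lemma \ref{lem:korn}(a), $\norm{\E(\bu\circ\Theta)}_{L^2}\le(1+c\omega)\norm{\E(\bu)}_{L^2}$ and $\norm{\div(\bu\circ\Theta)}_{L^2}\lesssim\omega\norm{\E(\bu)}_{L^2}$. For $f\in H^1(\T)$, the first bound in \eqref{eq:feet} gives
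\[
\norm{f\circ s_{\Y}-f\circ s_{\X}}_{L^2(V)}\lesssim\epsilon\,\Big\|\int_{\abs{s'-s}\le c\epsilon\omega}\abs{f_s(s')}\,ds'\Big\|\lesssim\epsilon^2\omega\norm{f_s}\,.
\]
Apply this to $f=\bv$, $\bv_s$ and $\X_{ss}$, and use the last bound in \eqref{eq:feet}. We find that the gradient of the second term of $\bw$ has $L^2$ norm $\lesssim\mc R$. Lemma \ref{lem:korn}(b) for the curve $\Y$ gives \eqref{eq:shape}.
\end{proof}

We record a cruder consequence, in which $C$ may depend on $\epsilon$, $\norm{\X_{sss}}$ and $\norm{\Y_{sss}}$. Let $\Gamma(\bv)=\norm\Z_{C^1}\norm\bv_{H^2}+\norm\Z_{H^2}\norm\bv_{C^1}$. Using \eqref{eq:shape} in both directions gives $\abs{(a_{\X}-a_{\Y})(\bv,\bv)}\le C\norm\bv_{H^{1/2}}\Gamma(\bv)$. We polarize, after scaling $\bv$ and $\bw$ to have equal $H^{1/2}$ norms, and obtain
\begin{equation}\label{eq:lip}
\abs{(a_{\X}-a_{\Y})(\bv,\bw)}\le C\big(\norm\bv_{H^{1/2}}\Gamma(\bw)+\norm\bw_{H^{1/2}}\Gamma(\bv)\big)\,.
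\end{equation}

\subsection{Comparison with resistive force theory}
Nearby strands enter the error only through the quantity
\[
\Lambda(\X)=\norm{\log d}\,,\qquad d(s)=\min_{\abs{\sigma-s}\ge\ell}\abs{\X(s)-\X(\sigma)}\le\ell\,.
\]
It is at most $c\abs{\log\rho}$ on $\mc K_\rho$, and we will see that it stays bounded at a transverse collision.

\begin{proposition}\label{prop:RFT}
For admissible $\X$, $\bv\in H^{1/2}(\T)$ and $\bph\in H^1(\T)$,
\begin{equation}\label{eq:consist}
\abs{a_{\X}(\bv,\bph)-a^0_{\X}(\bv,\bph)}\lesssim\Lambda(\X)L^{-1/2}\,a_{\X}(\bv,\bv)^{1/2}\norm\bph_{H^1}\,.
\end{equation}
\end{proposition}

\begin{proof}
Assume $\norm\bph_{H^1}=1$. Then $\bff=({\bf I}-\frac12\X_s\otimes\X_s)\bph$ is bounded in $C^{1/2}$. Let
\[
\W(\bx)=\int_\T\mc G(\bx-\X(\sigma))\bff(\sigma)\,d\sigma\,,\qquad\mc G(\bz)=\frac1{8\pi}\Big(\frac{\bf I}{\abs\bz}+\frac{\bz\otimes\bz}{\abs\bz^3}\Big)\,,
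\]
with its usual pressure. Fix $\bx=\X(s)+\by$ with $\by\perp\X_s(s)$ and $\epsilon\le\abs\by<b\epsilon$.

If $\abs{\sigma-s}\ge\ell$, then $\abs{\bx-\X(\sigma)}\ge\frac12\abs{\X(s)-\X(\sigma)}$. By \eqref{eq:ahlfors}, these $\sigma$ contribute $O(\abs{\log d(s)})$ to $\W$, and $O(1/d(s))$ to $\nabla\W$ and to the pressure.

If $\sigma=s+h$ with $\abs h\le\ell$, put $\bz=\by-h\X_s(s)$. By \eqref{eq:local}, $\abs{\bx-\X(\sigma)-\bz}\le M\abs h^{3/2}\le\abs\bz/4$. Replacing $\bx-\X(\sigma)$ by $\bz$ and $\bff(\sigma)$ by $\bff(s)$ therefore changes $\W$ by at most $c\int_{-\ell}^\ell(\epsilon+\abs h)^{-1/2}dh\lesssim1$. It changes $\nabla\W$ and the pressure by at most $c\int_{-\ell}^\ell(\epsilon+\abs h)^{-3/2}dh\lesssim\epsilon^{-1/2}$. For the resulting straight segment, $\int_{-\ell}^\ell\mc G(\bz)\,dh=\frac L{4\pi}({\bf I}+\X_s\otimes\X_s)+O(1)$. Altogether,
\begin{equation}\label{eq:W}
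\Big|\W(\bx)-\frac L{4\pi}\bph(s)\Big|\lesssim\abs{\log d(s)}\,,\qquad\abs{\nabla\W(\bx)}\lesssim\epsilon^{-1}\,.
\end{equation}

Let $\bff_W(s)$ be the traction of $\W$ on $\p\Sigma_\epsilon$, for the normal $-\by/\epsilon$, integrated against the surface element $\epsilon(1-\by\cdot\X_{ss})\,d\theta$. The stress of a Stokeslet is $-\frac3{4\pi}(\bz\cdot\bff)\,\bz\otimes\bz/\abs\bz^5$. For an infinite straight line, the integrated traction is therefore
\[
\frac{3\epsilon^2}{4\pi}\int_0^{2\pi}\!\!\int_\R\frac{\by\otimes\by+h^2\X_s\otimes\X_s}{(\epsilon^2+h^2)^{5/2}}\,dh\,d\theta\;\bff(s)=\bff(s)\,.
\]
The range $\abs h>\ell$ contributes $O(\epsilon)$. The preceding estimates thus give $\abs{\bff_W-\bff}\lesssim\epsilon^{1/2}+\epsilon\abs{\X_{ss}}+\epsilon/d$. Since $\epsilon\le d\le1/4$, we have $\epsilon/d\le\abs{\log d}/L$, and so $\norm{\bff_W-\bff}\lesssim\Lambda/L$.

The Stokes flow $\W'=\frac L{4\pi}\bu_{\bph}-\W$ has the same trace as $\bw=\chi\,(\frac L{4\pi}\bph\circ s_{\X}-\W)$. By \eqref{eq:W}, $\norm{\nabla\bw}_{L^2(S)}\lesssim\Lambda+\epsilon L\lesssim\Lambda$. Lemma \ref{lem:korn}(b) gives $\norm{\E(\W')}_{L^2(\Omega)}\lesssim\Lambda$. By Green's formula,
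\[
a_{\X}(\bv,\bph)=\int_\T\bff_W\cdot\bv\,ds+\int_\Omega2\E(\bu_{\bv}):\E(\W')\,d\bx\,.
\]
Since $\int\bff\cdot\bv=a^0_{\X}(\bv,\bph)$ and $\norm\bv+L^{1/2}\norm{\E(\bu_{\bv})}_{L^2}\lesssim a_{\X}(\bv,\bv)^{1/2}$, this proves \eqref{eq:consist}.
\end{proof}

\section{The tension and contact determination problem}\label{sec:TDP}
We now study \eqref{eq:FB} at a fixed time, for a given $F\in H^{-1}(\T)$. The following terms let us treat positive and zero thickness together.

A \emph{configuration} of thickness $\rho\ge0$ consists of a curve $\X\in\mc A_M$, a compact set $\mc C\subset\T^2$, and a continuous unit field $\bn$ on $\mc C$ which is orthogonal to both tangents and satisfies $\jump\X=\rho\bn$. A field $\bph$ is \emph{inextensible} if $\X_s\cdot\bph_s=0$, and \emph{opening} if $\bn\cdot\jump\bph>0$ on $\mc C$. We say that $F$ \emph{balances} the configuration if
\begin{equation}\label{eq:VI}
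J(\bph):=F(\bph)+\int_\T\X_{ss}\cdot\bph_{ss}\,ds\ge0\qquad\text{for all inextensible opening }\bph\in H^2(\T)\,.
\end{equation}
Clearly \eqref{eq:FB} implies \eqref{eq:VI}.

\subsection{Three families of test fields}
First we construct a right inverse of $\bph\mapsto\X_s\cdot\bph_s$. For a unit vector $\be$, the function $\be\cdot\X_s$ vanishes somewhere on $\T_i$. By \eqref{eq:local}, the matrix $\int_{\T_i}({\bf I}-\X_s\otimes\X_s)\,ds$ is therefore at least $\frac\ell2{\bf I}$. Given a scalar $g$, we can thus define $Bg$ on each circle by
\[
(Bg)_s=g\X_s+({\bf I}-\X_s\otimes\X_s)\bm c_i\,,\qquad Bg(0)=0\,,
\]
where the vector $\bm c_i$ makes $Bg$ periodic and $\abs{\bm c_i}\lesssim\norm g_{L^1}$. Then $B$ maps $H^1$ to $H^2$, and
\begin{equation}\label{eq:B}
\begin{gathered}
\X_s\cdot(Bg)_s=g\,,\qquad\X_{ss}\cdot(Bg)_{ss}=(g-\bm c_i\cdot\X_s)\abs{\X_{ss}}^2\,,\\
\norm{Bg}_\infty\lesssim\norm g_{L^1}\,,\qquad\norm{Bg}_{H^1}\lesssim\norm g\,.
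\end{gathered}
\end{equation}

Next we change the lengths by a smooth field on $\R^3$. Such a field barely affects the contacts. This is the only place in the proofs of the two theorems where rational independence is used.

\begin{lemma}\label{lem:length}
For $\X\in\mc A_M$ and $\beta\in\R^m$ there is $\bxi:\R^3\to\R^3$ with $\norm\bxi_{C^2}\lesssim\abs\beta$ and
\[
\lambda_i(\bxi):=\int_{\T_i}\X_s\cdot(\bxi\circ\X)_s\,ds=\beta_i\,,\qquad i=1,\dots,m\,.
\]
\end{lemma}

\begin{proof}
The image of the unit ball of $C^2$ under $(\lambda_1,\dots,\lambda_m)$ is convex. If the lemma fails, there are therefore curves $\X^j\in\mc A_M$ and unit vectors $\sigma^j\to\sigma$ such that $\sum_i\sigma^j_i\lambda^j_i\to0$ in $(C^2)^*$. Say $\sigma_1\ne0$, and translate so that the first filament stays bounded. Along a subsequence, each filament either converges in $C^1$ and weakly in $H^2$, or leaves every compact set. Discard the latter ones. The limit $\X$ satisfies
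\begin{equation}\label{eq:relation}
\sum_i\sigma_i\int_{\T_i}\X_{ss}\cdot\bxi(\X)\,ds=0\qquad\text{for all }\bxi\in C^2_c(\R^3)\,.
\end{equation}

Two $H^2$ arcs have the same curvature vector a.e.\ on their intersection. Indeed, non-tangential intersections are isolated. Near a tangential one, both arcs are graphs of $H^2$ functions over one line, and the derivatives of these functions agree a.e.\ where the functions agree. Call the common curvature vector $\bm\kappa(\bx)$, and let $\theta_i(\bx)$ be the number of preimages of $\bx$ in $\T_i$. Then \eqref{eq:relation} says exactly that $\sum_i\sigma_i\theta_i(\bx)=0$ for $\mc H^1$-a.e.\ $\bx$ with $\bm\kappa(\bx)\ne0$.

This is a linear system for $\sigma$ with integer coefficients. It has a nonzero solution, so it has a nonzero integer solution $k$. Using $k$ in \eqref{eq:relation}, with $\bxi(\bx)=\bx$ near the curve, gives $\sum k_il_i=0$. This is a contradiction.
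\end{proof}

Finally we open all the contacts. Each piece of the curve repels its surroundings out to distance $R\rho$. Near a strand this produces an expansion of size $\log R$, whereas the compression caused by the cutoff is bounded independently of $R$.

\begin{lemma}\label{lem:open}
For $\X\in\mc A_M\cap\mc K_\rho$ with $0<\rho\le\rho_0$, there is $\bps\in H^2(\T)$ such that
\[
\bn\cdot\jump\bps\ge1\ \text{ on }\mc C(\X)\,,\qquad\norm\bps+\rho\norm\bps_{H^1}+\rho^2\norm\bps_{H^2}\lesssim1\,.
\]
\end{lemma}

\begin{proof}
Let $\phi\ge0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $\abs{\phi'}\le2$. Write $\langle\bz\rangle=(1+\abs\bz^2)^{1/2}$. For $2\le R\le\ell/\rho$ define
\[
\bm k(\bz)=\phi\Big(\frac{\abs\bz}R\Big)\frac{\bz}{\langle\bz\rangle}\,,\qquad\bxi(\bx)=\frac1\rho\int_\T\bm k\Big(\frac{\bx-\X(\sigma)}\rho\Big)\,d\sigma\,.
\]
For a unit vector $\bn$ we have
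\[
\bn\cdot\nabla\bm k(\bz)\bn\ge\frac{\langle\bz\rangle^2-(\bz\cdot\bn)^2}{\langle\bz\rangle^3}\,1_{\abs\bz\le R}-\frac2R\,1_{\abs\bz\le2R}\,.
\]
Let $(s,s')$ be a contact pair with normal $\bn$, and let $\bx=\X(s)-\vartheta\rho\bn$ with $0\le\vartheta\le1$. By \eqref{eq:ahlfors}, the last term contributes at least $-c$ to $\rho\,\bn\cdot\nabla\bxi(\bx)\bn$, with $c$ independent of $R$.

The first term is nonnegative, and we keep only those $\sigma$ with $h=\abs{\sigma-s}/\rho\le R-1$. For these, $\bz=(\bx-\X(\sigma))/\rho$ satisfies $\abs\bz\le1+h$ and $\abs{\bz\cdot\X_s(s)}\ge3h/4$, by \eqref{eq:local} and because $\bn\perp\X_s(s)$. So the first term is at least $c'/(1+h)$ for an absolute constant $c'>0$. Hence
\[
\rho\,\bn\cdot\nabla\bxi(\bx)\bn\ge c'\log R-c\,.
\]
Fix $R$ so that the right side is at least $1$, and take $\rho_0\le\ell/R$. Integration in $\vartheta$ shows that $\bps=\bxi\circ\X$ satisfies $\bn\cdot\jump\bps\ge1$. By \eqref{eq:ahlfors}, $\abs{\nabla^j\bxi}\lesssim\rho^{-j}$ for $j\le2$, which gives the bounds.
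\end{proof}

\subsection{Bounds for the multipliers}
\begin{proposition}\label{prop:mult}
There is $c_0>0$ with the following property. Consider a configuration admitting $\bps\in H^2$ with $\bn\cdot\jump\bps\ge1$ on $\mc C$ and $\rho\norm\bps\le c_0$. Suppose that $F$ balances it, and that
\begin{equation}\label{eq:Phi}
\abs{F(\bph)}\le\Phi\,\big(\norm\bph+\delta\norm\bph_{H^1}\big)\quad\text{for all }\bph\,,\qquad0\le\delta\le1\,.
\end{equation}
Then $\X\in H^3$, and \eqref{eq:FB} holds for some $\tau\in L^2$ and some $\mu\ge0$ on $\mc C$. Writing $\abs\mu$ for the mass of $\mu$ and $N=1+\abs\mu+\Phi$, we have
\begin{align}
\abs\mu&\lesssim\norm\bps_{H^2}+\Phi\big(\norm\bps+\delta\norm\bps_{H^1}\big)\,,\label{eq:mu}\\
\norm{\X_{ss}}_\infty^2&\lesssim\norm{\X_{sss}}\lesssim N^{2/3}+\delta\Phi\,.\label{eq:H3}
\end{align}
Moreover, for every $\Y\in\mc A_M$, the difference $\Z=\X-\Y$ satisfies
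\begin{equation}\label{eq:mono}
F(\Z)+\int_\T\X_{ss}\cdot\Z_{ss}\le c\big(\norm{\Z_s}_\infty^2+N\norm{\Z_s}^2+\delta\Phi\norm{\Z_s}_\infty\norm{\Z_s}\big)+\int\bn\cdot\jump\Z\,d\mu\,.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:VI}, the subspace $\{(-J(\bph),\bn\cdot\jump\bph):\bph\text{ inextensible}\}$ of $\R\times C(\mc C)$ misses the open cone of strictly positive elements. The Hahn--Banach theorem gives $\lambda\in\{0,1\}$ and $\mu\ge0$, not both zero, such that $\lambda J(\bph)=\int\bn\cdot\jump\bph\,d\mu$ for inextensible $\bph$. Define $\tau\in H^{-1}$ by
$\langle\tau,g\rangle=\int\bn\cdot\jump{Bg}\,d\mu-\lambda J(Bg)$.
Since $\bph-B(\X_s\cdot\bph_s)$ is inextensible,
\begin{equation}\label{eq:FJ}
\lambda J(\bph)+\langle\tau,\X_s\cdot\bph_s\rangle=\int\bn\cdot\jump\bph\,d\mu\qquad\text{for all }\bph\in H^2\,.
\end{equation}
By \eqref{eq:B},
\begin{equation}\label{eq:tau}
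\big|\langle\tau+\lambda\abs{\X_{ss}}^2,g\rangle\big|\lesssim N\norm g_{L^1}+\delta\Phi\norm g\,.
\end{equation}
In particular $\tau+\lambda\abs{\X_{ss}}^2\in L^2$. If $\lambda=1$, then \eqref{eq:FJ} shows that $\X_{sss}-\tau\X_s\in L^2$. This gives in turn $\X_{sss}\in L^1$, $\X_{ss}\in L^\infty$, $\tau\in L^2$ and $\X\in H^3$. For either value of $\lambda$, \eqref{eq:FJ} thus extends to $\bph\in H^1$, with the bending term written as $-\lambda\int\X_{sss}\cdot\bph_s$.

We now make $\bps$ inextensible. Take $\bxi$ from Lemma \ref{lem:length} with $\beta_i=-\int_{\T_i}\X_{ss}\cdot\bps$, so that $\norm\bxi_{C^2}\lesssim\norm\bps$. Put $\bps'=\bps-\bxi\circ\X$. Then $\int_{\T_i}\X_{ss}\cdot\bps'=0$, and $\bn\cdot\jump{\bps'}\ge1-c\rho\norm\bps\ge1/2$ on $\mc C$. The function
\[
\alpha=\X_s\cdot\bps'-\int_0^s\X_{ss}\cdot\bps'
\]
is periodic, with $\alpha_s=\X_s\cdot\bps'_s$. Hence $\bph=\bps'-\alpha\X_s$ is inextensible, and it satisfies $\norm\bph\lesssim\norm\bps$ and $\norm\bph_{H^1}\lesssim\norm\bps_{H^1}$. As $\bn$ is orthogonal to the tangents, we still have $\bn\cdot\jump\bph\ge1/2$. So \eqref{eq:FJ} gives $\abs\mu\le2\lambda J(\bph)$. If $\lambda=0$ then $\mu=0$, which is excluded. Thus $\lambda=1$, and \eqref{eq:mu} follows from the identity
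\[
-\int_\T\X_{sss}\cdot(\alpha\X_s)_s\,ds=\frac32\int_\T\alpha_s\abs{\X_{ss}}^2\,ds\,.
\]

Let $G=\norm{\X_{sss}}$. Since $\X_{ss}$ has mean zero on each circle, $G\gtrsim1$ and $\norm{\X_{ss}}^2_\infty\lesssim G$. Take $\bph=\X_{ss}$ in \eqref{eq:FJ} and $g=\abs{\X_{ss}}^2$ in \eqref{eq:tau}. This gives
\[
G^2=F(\X_{ss})-\int_\T\tau\abs{\X_{ss}}^2\,ds-\int\bn\cdot\jump{\X_{ss}}\,d\mu\lesssim(1+\delta\Phi)G+NG^{1/2}\,,
\]
which proves \eqref{eq:H3}. Finally, $\abs{\X_s}=\abs{\Y_s}=1$ implies $\X_s\cdot\Z_s=\frac12\abs{\Z_s}^2$. So \eqref{eq:mono} follows from \eqref{eq:FJ} with $\bph=\Z$ and \eqref{eq:tau} with $g=\abs{\Z_s}^2$.
\end{proof}

For $0<\rho\le\rho_0$, Lemma \ref{lem:open} shows that the proposition applies to every $\X\in\mc A_M\cap\mc K_\rho$. If also $\Y\in\mc K_\rho$, then $\rho^2\le\abs{\rho\bn-\jump\Z}^2$ on $\mc C(\X)$. In this case, therefore,
\begin{equation}\label{eq:thick}
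\abs\mu\lesssim\rho^{-2}+\Phi\,(1+\delta/\rho)\,,\qquad\bn\cdot\jump\Z\le\frac2\rho\norm\Z_\infty^2\quad\text{on }\mc C(\X)\,.
\end{equation}

\subsection{Passage to the limit}
The next lemma will be used for the limits in the time step, in $t$, and in $\epsilon$.

\begin{lemma}\label{lem:closed}
Let $(\X^j,\mc C^j,\bn^j)(t)$ and $(\X,\mc C,\bn)(t)$ be configurations for $t\in[0,T]$, with $\X\in C([0,T];C^1)$ and $\X^j\to\X$ uniformly in $C^1$. Assume that:
\begin{enumerate}
\item[(i)] if, along a subsequence, $t_j\to t$ and $\mc C^j(t_j)\ni q_j\to q$, then $q\in\mc C(t)$ and $\bn^j(q_j,t_j)\to\bn(q,t)$;
\item[(ii)] $F^j(t)$ balances $\X^j(t)$ for a.e.\ $t$, and $F^j\rightharpoonup F$ in $L^2(0,T;H^{-1})$.
\end{enumerate}
Then $F(t)$ balances $\X(t)$ for a.e.\ $t$.
\end{lemma}
Condition (i) is automatic for the contact sets of curves in $\mc K_\rho$ with $\rho>0$ fixed.

\begin{proof}
We may assume that $\norm{F^j}_{H^{-1}}\rightharpoonup\Psi$ in $L^2(0,T)$. Let $t_0$ be a Lebesgue point of both $F$ and $\Psi$, and let $\bph$ be inextensible and opening for $\X(t_0)$. Put
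\[
g=\X^j_s(t)\cdot\bph_s=(\X^j_s(t)-\X_s(t_0))\cdot\bph_s\,,
\]
and let $B$ be the operator associated with $\X^j(t)$. For $j$ large and $t$ near $t_0$, the field $\bph-Bg$ is inextensible and opening for $\X^j(t)$, by (i) and \eqref{eq:B}. Hence, again by \eqref{eq:B},
\[
F^j(t)(\bph)+\int_\T\X^j_{ss}(t)\cdot\bph_{ss}\,ds\ge-c\big(1+\norm{F^j(t)}_{H^{-1}}\big)\norm{\X^j(t)-\X(t_0)}_{C^1}\norm{\bph_s}_\infty\,.
\]
Average over $[t_0,t_0+h]$, let $j\to\infty$, and then let $h\to0$. Since $\X$ is weakly continuous in $H^2$, we obtain \eqref{eq:VI} at $t_0$.
\end{proof}

\section{Evolution}\label{sec:evolution}
In this section we prove Theorem \ref{thm:global}.

\subsection{Time discretization}
Fix a time step $h>0$ and let $\X^0=\X^{\rm in}$. Given an admissible $\X^k$, let $\X^{k+1}$ minimize
\[
\frac12\norm{\X_{ss}}^2+\frac1{2h}\,a_{\X^k}(\X-\X^k,\X-\X^k)\qquad\text{over }\X\in\mc K_\rho\,.
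\]
A minimizer exists, because $\mc K_\rho$ is weakly closed in $H^2$ and the functional is convex, continuous and coercive. It lies in $\mc A_M$. For $k\ge1$ set
\[
\bv^k=\frac{\X^k-\X^{k-1}}h\,,\quad F_k=a_{\X^{k-1}}(\bv^k,\cdot)\,,\quad D_k=F_k(\bv^k)\,,\quad P_k=\norm{\bv^k_{ss}}\,.
\]
Comparison with $\X^{k-1}$ gives $hD_k\le\norm{\X^{k-1}_{ss}}^2-\norm{\X^k_{ss}}^2$, and therefore
\begin{equation}\label{eq:DP}
D_k\le2MP_k\,,\qquad k\ge1\,.
\end{equation}

By \eqref{eq:B} and the implicit function theorem, every inextensible $\bph\in H^2$ is the initial velocity of a $C^1$ path in $H^2$ of arclength-parameterized curves through $\X^k$. If $\bph$ is opening, this path stays in $\mc K_\rho$ for small positive values of its parameter. Hence $F_k$ balances $\X^k$.

For $k=0$ we set $F_0(\bph)=-\int\X^{\rm in}_{ssss}\cdot\bph$, which balances $\X^0$, together with $D_0=\epsilon^{-5}$ and $P_0=0$. By \eqref{eq:coercive} and the hypothesis on $\X^{\rm in}$, each $F_k$ satisfies \eqref{eq:Phi} with $\delta=\epsilon$ and $\Phi=c(LD_k)^{1/2}$. By \eqref{eq:thick} and \eqref{eq:H3},
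\begin{equation}\label{eq:Nk}
N_k\lesssim\epsilon^{-2}+(LD_k)^{1/2}\,,\qquad\text{and}\qquad\norm{\X^k_{ss}}_\infty^2\lesssim\norm{\X^k_{sss}}\lesssim L^{1/2}\epsilon^{-5/3}\quad\text{if }D_k\le\epsilon^{-5}\,.
\end{equation}
Thus, if $D_k\le\epsilon^{-5}$, the curve $\X^k$ satisfies \eqref{eq:nokink}. In particular it is admissible, and the scheme can be continued.

\subsection{A barrier for the dissipation}
\begin{proposition}\label{prop:barrier}
If $\rho_0$ is small and $h$ is small depending on $\epsilon$, then all $\X^k$ are defined, and
\[
D_k+hP_k^2\le\epsilon^{-5}\,,\qquad\sum_{kh\le T}hP_k^2\le2\epsilon^{-5}+T\epsilon^{-10}\,.
\]
\end{proposition}

\begin{proof}
Assume the first bound up to step $k$. Let $\bv=\bv^{k+1}$ and $Q=P_k+P_{k+1}+\epsilon^{-5}$. Then $D_k+D_{k+1}\lesssim Q$ by \eqref{eq:DP}, and $N_k+N_{k+1}\lesssim(LQ)^{1/2}$. By \eqref{eq:coercive},
\[
\norm\bv\lesssim Q^{1/2}\,,\qquad\norm\bv_{H^{1/2}}\lesssim\epsilon^{-1/2}Q^{1/2}\,,\qquad\norm\bv_{H^2}\lesssim Q\,.
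\]
Interpolation, together with $\norm f_\infty^2\lesssim\norm f\norm f_{H^1}$, gives
\begin{equation}\label{eq:interp}
\norm\bv_{H^1}\lesssim\epsilon^{-1/3}Q^{2/3}\,,\qquad\norm{\bv_s}_\infty\lesssim\epsilon^{-1/6}Q^{5/6}\,,\qquad\norm\bv_\infty\lesssim\epsilon^{-1/6}Q^{7/12}\,.
\end{equation}
The same bounds hold for $\bv^k$ when $k\ge1$.

Apply \eqref{eq:mono} and \eqref{eq:thick} to the pairs $(\X^{k+1},\X^k)$ and $(\X^k,\X^{k+1})$, add, and divide by $h$. Using \eqref{eq:interp} and then $Q^{-1}\le\epsilon^5$, we get
\begin{equation}\label{eq:step1}
\begin{aligned}
D_{k+1}-F_k(\bv)+hP_{k+1}^2&\lesssim h\norm{\bv_s}_\infty^2+h(LQ)^{1/2}\big(\norm{\bv_s}^2+\epsilon\norm{\bv_s}_\infty\norm{\bv_s}+\epsilon^{-1}\norm\bv_\infty^2\big)\\
&\lesssim hL^{1/2}\big(\epsilon^{-1/3}Q^{5/3}+\epsilon^{-2/3}Q^{11/6}+\epsilon^{1/2}Q^2+\epsilon^{-4/3}Q^{5/3}\big)\\
&\lesssim hL^{1/2}\epsilon^{1/6}Q^2\,.
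\end{aligned}
\end{equation}

Next we claim that
\begin{equation}\label{eq:step2}
F_k(\bv)\le\tfrac12D_k+\tfrac12D_{k+1}+chL\epsilon^{1/6}Q^2\,.
\end{equation}
For $k=0$ this holds because $F_0(\bv)\le c\epsilon^{-2}D_1^{1/2}\le(D_0D_1)^{1/2}$. For $k\ge1$ we have $F_k(\bv)\le D_k^{1/2}a_{\X^{k-1}}(\bv,\bv)^{1/2}$, and we use Proposition \ref{prop:shape} with $\X=\X^k$, $\Y=\X^{k-1}$ and $\Z=h\bv^k$. It applies for small $h$, since $\norm\Z^2_{H^2}\lesssim h\epsilon^{-5}$. From \eqref{eq:interp} and $Q^{-1}\le\epsilon^5$,
\[
\omega\lesssim h\epsilon^{2/3}Q\,,\qquad\norm{\bv_s}_\infty\lesssim\epsilon^{2/3}Q\,,\qquad\norm{\bv_s}\lesssim\epsilon^{4/3}Q\,.
\]
With \eqref{eq:Nk}, this gives
\[
\mc R\lesssim hQ^2\big(\epsilon^3+\epsilon^{8/3}+\epsilon^{13/3}\norm{\X^k_{sss}}\big)\lesssim hL^{1/2}\epsilon^{8/3}Q^2\,.
\]
Hence $F_k(\bv)\le(D_kD_{k+1})^{1/2}+c\omega Q+c\epsilon^{-5/2}L^{1/2}\mc R$, which proves \eqref{eq:step2}.

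Combining \eqref{eq:step1} and \eqref{eq:step2}, we find
\[
D_{k+1}-D_k+2hP_{k+1}^2\le\vartheta h\big(P_k^2+P_{k+1}^2+\epsilon^{-10}\big)\,,\qquad\vartheta=cL\epsilon^{1/6}\,.
\]
Choose $\rho_0$ so that $\vartheta\le1/4$ and $2M(2\vartheta)^{1/2}\le1/2$. Then $\mc D_k=D_k+hP_k^2$ satisfies
\begin{equation}\label{eq:step3}
\mc D_{k+1}-\mc D_k+\tfrac12hP_{k+1}^2\le\vartheta h\epsilon^{-10}\,.
\end{equation}
If $P_{k+1}^2\ge2\vartheta\epsilon^{-10}$, then $\mc D_{k+1}\le\mc D_k\le\epsilon^{-5}$. Otherwise \eqref{eq:DP} gives, for $h\le\epsilon^5$,
\[
\mc D_{k+1}\le2M(2\vartheta)^{1/2}\epsilon^{-5}+2\vartheta h\epsilon^{-10}\le\epsilon^{-5}\,.
\]
This closes the induction. Summing \eqref{eq:step3} gives the second bound.
\end{proof}

\subsection{Existence and uniqueness}
By Proposition \ref{prop:barrier} and \eqref{eq:Nk}, the piecewise affine interpolants are bounded in $H^1(0,T;H^2)\cap L^\infty(0,T;H^3)\cap W^{1,\infty}(0,T;H^{1/2})$ for every $T$. Along a sequence $h\to0$ they converge weakly-$*$ in these spaces to a path $\X$. By the Arzel\`a--Ascoli theorem, they and the piecewise constant interpolants also converge in $C^2(\T)$, locally uniformly in time. Thus $\X(t)\in\mc A_M\cap\mc K_\rho$, and \eqref{eq:nokink} holds.

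The piecewise constant functionals $F_k$ are bounded in $L^\infty(0,T;H^{-1})$. By \eqref{eq:lip}, they converge weakly to $a_{\X}(\X_t,\cdot)$. Lemma \ref{lem:closed} and Proposition \ref{prop:mult} show that $\X$ is a solution. It is a $C^1$-continuous path of embedded curves, so its link type is constant.

For uniqueness, suppose that two solutions $\X,\Y$ agree at time $t_0$, and let $\Z=\X-\Y$. Near $t_0$ we have $\omega\le\omega_0$. In this paragraph $C$ may depend on $\epsilon$ and on the two solutions. By \eqref{eq:mono} and \eqref{eq:thick},
\[
a_{\X}(\X_t,\Z)-a_{\Y}(\Y_t,\Z)+\norm{\Z_{ss}}^2\le C\norm\Z_{C^1}^2\,.
\]
The function $e=a_{\X}(\Z,\Z)$ is comparable to $\norm\Z^2_{H^{1/2}}$. By \eqref{eq:lip} it is absolutely continuous, and
\begin{align*}
e'&\le2a_{\X}(\Z_t,\Z)+C\norm{\X_t}_{H^2}\norm\Z_{H^{1/2}}\norm\Z_{H^2}\,,\\
\abs{(a_{\X}-a_{\Y})(\Y_t,\Z)}&\le C\big(\norm\Z_{C^1}+\norm{\Y_t}_{H^2}\norm\Z_{H^{1/2}}\big)\norm\Z_{H^2}\,.
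\end{align*}
Since $\norm\Z_{C^1}\lesssim\norm\Z^{1/4}\norm\Z_{H^2}^{3/4}$, Young's inequality gives $e'\le C(1+\norm{\X_t}^2_{H^2}+\norm{\Y_t}^2_{H^2})\,e$. The coefficient is integrable, so $\X=\Y$ for some time after $t_0$. This proves uniqueness.

\subsection{Long-time behavior}\label{subsec:long}
Let $t_j\to\infty$. Along a subsequence, the distance between any two filaments at time $t_j$ either stays bounded or tends to infinity. This divides the filaments into groups. Translate each group by a vector depending only on $j$, so that the groups lie in fixed, well-separated balls. Let $\X^j(t)$, $0\le t\le1$, be the resulting translate of $\X(t_j+t)$.

By \eqref{eq:energy} and \eqref{eq:coercive}, $\X^j_t\to0$ in $L^2(0,1;L^2)$, and $F^j(t)=a_{\X}(\X_t,\cdot)|_{t_j+t}$ tends to zero in $L^2(0,1;H^{-1})$. For large $j$ the translations change neither the link type nor the contacts, so $F^j(t)$ balances $\X^j(t)$. By \eqref{eq:nokink}, a subsequence of $\X^j$ converges uniformly in $C^2$ to a time-independent curve $\X^\infty\in\mc K_\rho$. This curve is embedded, and so has the same link type. By Lemma \ref{lem:closed} and Proposition \ref{prop:mult}, it satisfies \eqref{eq:FB} with $F=0$. This completes the proof of Theorem \ref{thm:global}.\hfill$\square$

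\section{Convergence to resistive force theory}\label{sec:limit}
Both bounds in \eqref{eq:thick} degenerate as $\rho\to0$. We first find substitutes near a transverse curve. We then construct the limit by compactness, and obtain uniqueness and the rates from a single stability estimate.

\subsection{Geometry near a transverse curve}
By \eqref{eq:local}, the two parameters of a double point are at least $\ell$ apart. It follows by compactness that a transverse curve has finitely many double points, and that transverse curves form a $C^1$-open subset of $\mc A_M$. A \emph{common normal} at $q=(s,s')$ means a unit vector orthogonal to both tangents.

\begin{lemma}\label{lem:chart}
Let $\Y_0\in\mc A_M$ be transverse. At each $q_0\in\mc C(\Y_0)$ choose a common normal $\bnu$, odd under exchange of $s$ and $s'$. There are disjoint open squares $V$ about the points $q_0$, a smooth field $\bps$ with $\jump\bps=2\bnu$ on each $V$, a $C^1$-neighborhood $\mc O\subset\mc A_M$ of $\Y_0$, and a constant $C$, such that the following hold for $\X,\Y\in\mc O$ and each $V$.
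\begin{enumerate}
\item[(i)] There is exactly one $q_{\X}\in V$ at which $\jump\X$ is a multiple $g(\X)\bnu$ of $\bnu$. Both $q_{\X}$ and $g(\X)$ are continuous in $\X$, and $\abs{q-q_{\X}}\le C\abs{\jump\X(q)}$ on $V$.
\item[(ii)] If $\bn$ is a common normal of $\X$ at $q\in V$, then $\abs{\bn\cdot\bnu}\ge1/2$. If moreover $\jump\X(q)$ is a positive multiple of $\bn$, then $g(\X)\,\bn\cdot\bnu>0$.
\item[(iii)] Let $\bn$ be a common normal of $\X$ at $q\in V$, with $\bn\cdot\bnu>0$ and $\jump\X(q)=\rho\bn$ for some $0\le\rho\le1$. If $g(\Y)\ge0$, then $\Z=\X-\Y$ satisfies
\[
\bn\cdot\jump\Z(q)\le C\big(\norm\Z_\infty\norm{\Z_s}_\infty+(\rho+\norm\Z_\infty^2)\norm{\X_{ss}}_\infty\big)\,.
\]
\item[(iv)] We have $\abs{\jump\X}\ge1/C$ at all pairs outside the squares with $\abs{s-s'}\ge\ell$, and $\Lambda(\X)\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are no triple points. So for small squares we may take $\bps=\bnu$ near $s$ and $\bps=-\bnu$ near $s'$, for each $q_0=(s,s')$.

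We choose first $V$ and then $\mc O$ small. The projection of $\jump\X$ onto $\bnu^\perp$ is then $C^1$-close on $V$ to an invertible affine map vanishing at $q_0$. The inverse function theorem gives (i), with $C$ independent of the size of $V$.

The first claim in (ii) follows by continuity. The gradient of $\bn\cdot\jump\X$ vanishes at $q$, so by \eqref{eq:local} it is small on $V$. With (i), this gives $\abs{\bn\cdot\jump\X(q)-g(\X)\,\bn\cdot\bnu}\le\frac12\abs{\jump\X(q)}$, and the second claim follows.

For (iii), put $r=\abs{q-q_{\Y}}$. By (i), $r\le C(\rho+\norm\Z_\infty)$. On the segment from $q$ to $q_{\Y}$, the gradient of $\bn\cdot\jump\Y$ is at most $C(\norm{\Z_s}_\infty+r\norm{\X_{ss}}_\infty)$. Since $\bn\cdot\jump\Y(q_{\Y})\ge0$,
\[
\bn\cdot\jump\Z(q)=\rho-\bn\cdot\jump\Y(q)\le\rho+Cr\big(\norm{\Z_s}_\infty+r\norm{\X_{ss}}_\infty\big)\,.
\]
This gives (iii), because $\norm{\Z_s}_\infty\le2$ and $\norm{\X_{ss}}_\infty\gtrsim1$.

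The first claim in (iv) follows by compactness. Together with (i), it shows that $Cd(s)\ge\min\{1,\operatorname{dist}(s,A)\}$, where $A$ is the finite set of first coordinates of the points $q_{\X}$. This bounds $\Lambda$.
\end{proof}

We call the data in Lemma \ref{lem:chart} a \emph{chart}. An \emph{atlas} on $[0,T]$ is a finite family of compact intervals $I$ whose relative interiors cover $[0,T]$, each with a chart. A path of configurations \emph{follows} the atlas if, for $t\in I$, its curve lies in $\mc O$ and satisfies $g\ge0$ in each square, and its contacts lie in the squares and satisfy $\bn\cdot\bnu>0$. For such a path $\bn\cdot\jump\bps\ge1$ at the contacts. Thus Proposition \ref{prop:mult} applies for small $\rho\ge0$ and gives
\begin{equation}\label{eq:thin}
\abs\mu\le C(1+\Phi)\,,
\end{equation}
with $C$ independent of $\rho$.

\subsection{Construction of the limit}\label{subsec:compact}
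Let $\X^j=\X^{\epsilon_j,\rho_j}$ with $\epsilon_j\to0$. In case (a) we take $\rho_j=\rho$, and in case (b) we let $\rho_j\to0$. By \eqref{eq:energy} and \eqref{eq:coercive}, $\X^j_t$ is bounded in $L^2(0,\infty;L^2)$. Along a subsequence, $\X^j$ therefore converges in $C^1(\T)$, locally uniformly on $[0,\infty)$, to a path $\Y$ in $\mc A_M$, and $\X^j_t\rightharpoonup\Y_t$. If $\Lambda(\X^j(t))$ is bounded for $t\le T$, then \eqref{eq:consist} and \eqref{eq:energy} give
\begin{equation}\label{eq:Fconv}
a_{\X^j}(\X^j_t,\cdot)\rightharpoonup a^0_{\Y}(\Y_t,\cdot)\qquad\text{in }L^2(0,T;H^{-1})\,.
\end{equation}
In case (a) we have $\Lambda\lesssim\abs{\log\rho}$. So $\Y$ is a global solution of thickness $\rho$, by Lemma \ref{lem:closed} and Proposition \ref{prop:mult}.

In case (b), let $T_*\in(0,\infty]$ be the first time at which $\Y$ is not transverse, and let $T<T_*$. Choose an atlas on $[0,T]$ such that $\Y(t)\in\mc O$ for $t\in I$. The same then holds for $\X^j$ when $j$ is large, and \eqref{eq:Fconv} follows from Lemma \ref{lem:chart}(iv). Since $\X^j(t)$ is embedded, each function $g(\X^j(t))$ is nonzero and has constant sign on $I$. After passing to a subsequence, we can choose the signs of the vectors $\bnu$ so that all these functions are positive. By Lemma \ref{lem:chart}(ii), $\X^j$ then follows the atlas.

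At a contact point $(q_0,t_0)$ of $\Y$, let $\bn$ be the common normal with $\bn\cdot\bnu>0$. This does not depend on the chart. To see why, let $q_j$ minimize $\abs{\jump{\X^j}(\cdot,t_0)}$ over a small fixed disc about $q_0$. Then $q_j\to q_0$, and the direction of $\jump{\X^j}(q_j,t_0)$ is a common normal. By Lemma \ref{lem:chart}(ii), in any of the charts, this direction converges to $\bn(q_0,t_0)$. Thus $\bn$ is well defined, continuous and odd.

Now take a chart centered at $\Y(t_0)$ with $\bnu=\bn(\cdot,t_0)$. The same points $q_j$ show that $g(\X^j(t))>0$ for $t=t_0$, and hence on a fixed interval about $t_0$. So $g(\Y(t))\ge0$ there, which is \eqref{eq:noncross}. Condition (i) of Lemma \ref{lem:closed} holds because $\X^j$ and $\Y$ follow the same atlas. That lemma and Proposition \ref{prop:mult} give \eqref{eq:FB} on $[0,T]$. By a diagonal argument, $(\Y,\bn)$ is a solution of thickness zero on $[0,T_*)$.

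\subsection{Stability estimate}
Let $\Y$ solve \eqref{eq:RFT} on $[0,T]$, and let $\X$ be either $\X^{\epsilon,\rho}$ or a second solution of \eqref{eq:RFT}. In case (a), both have the fixed thickness $\rho$, and we put $\bar\rho=0$. In case (b), we assume that both follow one atlas, and we let $\bar\rho\ge0$ be the thickness of $\X$, which we take small. Constants $C$ may depend on $\rho$ in case (a) and on the atlas in case (b). In both cases $\Lambda(\X)\le C$.

If $\X=\X^{\epsilon,\rho}$, set $\delta=CL^{-1/2}\le1$ and $D=a_{\X}(\X_t,\X_t)$. Otherwise set $\delta=0$ and $D=\norm{\X_t}^2$. By \eqref{eq:consist}, the drag on $\X$ satisfies \eqref{eq:Phi} with $\Phi=cD^{1/2}$. By \eqref{eq:thick} or \eqref{eq:thin}, the quantity $N$ for either curve is bounded by
\[
\mc N=C\big(1+D^{1/2}+\norm{\Y_t}\big)\,.
\]
By \eqref{eq:energy}, $\int_0^T\mc N^2dt$ is bounded independently of $\epsilon$ and $\bar\rho$. By \eqref{eq:H3}, both curvatures are at most $C\mc N^{1/2}$.

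Let $\Z=\X-\Y$. We add \eqref{eq:mono} for the pairs $(\X,\Y)$ and $(\Y,\X)$. The contact terms are bounded by \eqref{eq:thick} or Lemma \ref{lem:chart}(iii), and we replace $a_{\X}$ by $a^0_{\X}$ using \eqref{eq:consist}. We also use $\norm{\Z_s}_\infty\le2$ and the interpolation inequality
$\norm\Z_{H^1}^2+\norm\Z_\infty\norm{\Z_s}_\infty\lesssim\norm\Z\norm\Z_{H^2}$. The result is
\begin{equation}\label{eq:stab1}
\begin{gathered}
a^0_{\X}(\X_t,\Z)-a^0_{\Y}(\Y_t,\Z)+\norm{\Z_{ss}}^2\le C\mc I\,,\\
\mc I=\norm{\Z_s}_\infty^2+\mc N\norm\Z\norm\Z_{H^2}+\mc N^{3/2}\big(\norm\Z_\infty^2+\bar\rho\big)+\delta\mc N\norm\Z_{H^1}\,.
\end{gathered}
\end{equation}
Moreover $\abs{(a^0_{\X}-a^0_{\Y})(\X_t,\Z)}\lesssim\norm{\X_t}\norm{\Z_s}\norm\Z_\infty\le C\mc I$.

The function $e=a^0_{\Y}(\Z,\Z)$ is comparable to $\norm\Z^2$. Mollifying in time and integrating by parts in $s$, we see that it is absolutely continuous, with
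\[
e'=2a^0_{\Y}(\Z_t,\Z)+\int_\T\Y_t\cdot\big((\Y_s\cdot\Z)\Z\big)_s\,ds\,.
\]
The last integral is at most $c\norm{\Y_t}\norm\Z^2_{H^1}\le C\mc I$. Hence $e'+2\norm{\Z_{ss}}^2\le C\mc I$. Finally,
\[
\norm{\Z_s}^2_\infty\lesssim\norm\Z^{1/2}\norm\Z_{H^2}^{3/2}\,,\qquad\mc N^{3/2}\norm\Z^2_\infty\lesssim(\mc N\norm\Z)^{3/2}\norm\Z_{H^2}^{1/2}\,.
\]
Young's inequality now gives
\begin{equation}\label{eq:stab}
e'+\norm{\Z_{ss}}^2\le C\mc N^2\big(e+\delta^2+\bar\rho\big)\,.
\end{equation}

\subsection{Proof of Theorem \ref{thm:limit}}
In case (a), existence was shown in section \ref{subsec:compact}. Uniqueness and the error bound follow from \eqref{eq:stab} and Gr\"onwall's inequality.

In case (b), let $(\Y,\bn)$ and $(\Y',\bn')$ be two solutions with the same initial curve. Suppose that they agree before a time $t_0$ at which both are defined. Then $\Y(t_0)=\Y'(t_0)$, and we claim that $\bn=\bn'$ at $t_0$. If $t_0=0$, there are no contacts. If $t_0>0$ and $\bn'=-\bn$ at $(q_0,t_0)$, take a chart centered at $\Y(t_0)$. Applying \eqref{eq:noncross} to both solutions forces $g(\Y(t))=0$, in the square about $q_0$, for $t$ slightly less than $t_0$. So $(q_0,t_0)$ is a limit of earlier contact points, where $\bn=\bn'$. This contradicts continuity and proves the claim.

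Both solutions therefore follow one chart for a short time after $t_0$. There \eqref{eq:stab}, with $\delta=\bar\rho=0$, shows that they coincide. This proves uniqueness. In particular, the solution and the time $T_*$ of section \ref{subsec:compact} do not depend on the sequence. If $T_*<\infty$, then $\Y(t)$ has a $C^1$ limit at $T_*$ which is not transverse, so the solution is maximal.

Now fix $T<T_*$ and an atlas followed by $(\Y,\bn)$ on $[0,T]$, with each chart centered at a time in its interval. Then $\X^{\epsilon,\rho}$ follows this atlas for all small $\rho$. Indeed, every sequence with $\rho_j\to0$ has a subsequence which converges to $\Y$ and produces the normals $\bn$, by section \ref{subsec:compact} and uniqueness. Along it $g(\X^j(t))>0$ at the center of each chart, and hence on its whole interval. The error bound now follows from \eqref{eq:stab} with $\bar\rho=\rho$.\hfill$\square$

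\subsection{Proof of Corollary \ref{cor:rings}}
Each coordinate reflection maps $\X^{\rm in}$ to itself, up to an isometry of each $\T_i$. By uniqueness, $\X^{\epsilon,\rho}(t)$ has the same symmetries. So does the path $\Y$ of section \ref{subsec:compact}, for all $t\ge0$. Thus each filament stays in its coordinate plane and is symmetric about both axes of that plane.

By Wirtinger's inequality, $\int_{\T_i}\abs{\X_{ss}}^2\ge4\pi^2/l_i$, with equality only for a circle. The initial total is close to the sum of these minima, and the total never exceeds its initial value. By compactness, each filament therefore remains $C^1$-close to a circle centered at the origin. In particular it is embedded, avoids the origin, and meets each half-axis of its plane once, at a right angle. Two filaments can meet only on their common axis, where their tangents are perpendicular. Hence $\Y(t)$ is always transverse, and $T_*=\infty$.

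Since $\X^{\epsilon,\rho}$ stays embedded, filament $i$ always meets the $\be_{i+1}$-axis farther from the origin than filament $i+1$. The corresponding weak inequalities hold for $\Y$.

Suppose that $\Y$ satisfies \eqref{eq:FB} with $\mu=0$ for a.e.\ large $t$. Since $\Y_t\in L^2(0,\infty;L^2)$, we can apply Lemma \ref{lem:closed} to time translates of $\Y$, with empty contact sets. We obtain a $C^1$ limit whose filaments are closed planar elasticae. Such a curve is a circle or a figure-eight, possibly multiply covered \cite{LS2}, so ours are simple circles. The inequalities on the axes give $l_1\ge l_2\ge l_3\ge l_1$, contradicting rational independence.\hfill$\square$

\end{document}
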